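\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The pivotal exponent and the correlation length\\ of planar fractal percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Mandelbrot's fractal percolation in the unit square, with any subdivision parameter $N\ge2$, we show that the pivotal (four-arm) exponent at the critical point $p_c$ is exactly $2$. We also show that the correlation length has an essential singularity: as $p\nearrow p_c$, it lies between $\exp(c(p_c-p)^{-1/2})$ and $\exp(C(p_c-p)^{-1})$. After its jump at $p_c$, the crossing probability increases by at least $c\sqrt{p-p_c}$.

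The main intermediate result is a \emph{separation lemma} for fractal percolation. It gives up-to-constants estimates on the number of pivotal squares which remain uniform as $p\searrow p_c$.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and overview}
Fractal percolation goes back to Mandelbrot \cite{Man}. Fix an integer $N\ge2$ and $p\in[0,1]$. Cut $[0,1]^2$ into $N^2$ closed squares, keep each of them independently with probability $p$, and repeat inside every square that was kept. Let $F$ be the limit set, and let $\theta(p)$ be the probability that a component of $F$ meets both vertical sides. Chayes, Chayes and Durrett \cite{CCD} proved that there is $p_c\in(0,1)$ such that $F$ is a.s.\ totally disconnected for $p<p_c$, while $\theta(p)>0$ for all $p\ge p_c$. In particular $\theta$ jumps at $p_c$.

Later work has treated the mechanism and generality of this jump \cite{DM,BC10}, the curves contained in $F$ \cite{Mee,BCJM}, the limit $N\to\infty$ \cite{BC08}, and numerical bounds on $p_c$ \cite{Don}; see \cite{KT} for a recent survey. A two-parameter variant was studied by real-space renormalization in \cite{Mac}, and \cite{CCM} established parts of its phase diagram and a bound on its correlation length. The result closest to ours is due to Liu and Zhuang \cite[Section 2]{LZ}, who used monotonicity in $p$ to show that distinct clusters of removed squares do not touch, for all but countably many $p$. Their argument is qualitative and does not apply at a prescribed value such as $p_c$. To our knowledge, no critical exponent of the transition has been determined, for any $N$.

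Two analogies suggest what to expect. The first is the Brownian loop soup, whose clusters at intensity $\mathbf c\le1$ are described by CLE$_\kappa$ \cite{SW}. There $\kappa(\mathbf c)$ has a square-root singularity at $\mathbf c=1$, and the four-arm exponent at that intensity equals $2$ (see \cite{GNQ}). These facts come from conformal invariance, which fractal percolation does not have. The second is a one-dimensional recursion $x\mapsto f_p(x)$, like the one used in \cite{CCD} to prove $p_c<1$. Its largest fixed point disappears through a tangency, where the slope is $1$. If the tangency is quadratic, the fixed point moves like $\sqrt{p-p_c}$, and a subcritical orbit lingers for about $(p_c-p)^{-1/2}$ steps. However, the crossing probability of $F$ is not known to satisfy any such recursion.

In this paper, we prove that fractal percolation does have ``slope $1$'' at $p_c$, which means that its pivotal exponent is $2$. We also prove that both singularities are at least as strong as these analogies predict.

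\subsection{Critical behavior of fractal percolation}
A square is \emph{pivotal} if changing its state changes whether $F$ is crossed. Let $I_n(p)$ be the expected number of pivotal squares of side $N^{-n}$ that meet the strip $\Sigma=[1/4,3/4]\times[0,1]$. There are of order $N^{2n}$ such squares, so the following theorem says that the pivotal exponent is $2$.

\begin{theorem}\label{thm:main}
For every $N\ge2$, there exist $c,C>0$ such that
\begin{equation}\label{eq:main}
c\le I_n(p_c)\le C\quad\text{for all }n\ge4 .
\end{equation}
Moreover, $\theta(p)-\theta(p_c)\ge c\sqrt{p-p_c}$ for all $p\in[p_c,1]$.
\end{theorem}

Below $p_c$, we define the correlation length through rectangle crossings. Run the construction independently in the two halves of $[0,2]\times[0,1]$. Let $h_n(p)$ be the probability that, after $n$ steps, the short sides are joined by a chain of remaining squares in which consecutive squares share an edge. For $\delta\in(0,1)$, let
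\[
L_\delta(p):=\min\{N^n: h_n(p)<\delta\}.
\]

\begin{theorem}\label{thm:length}
For every $N\ge2$ and every small enough $\delta>0$, there exist $c,C>0$ such that
\[
\exp\big(c\,(p_c-p)^{-1/2}\big)\le L_\delta(p)\le\exp\big(C\,(p_c-p)^{-1}\big)\quad\text{for all }p\in[p_c/2,p_c).
\]
\end{theorem}

Thus the correlation length diverges faster than every power of $(p_c-p)^{-1}$, although the transition is discontinuous. We expect the exponent $1/2$ to be sharp in both theorems. This would correspond to the tangency being exactly quadratic, and we do not prove it.

\subsection{Up-to-constants estimate and separation lemma}
Behind Theorem~\ref{thm:main} is an estimate that holds in the whole connected phase.

\begin{theorem}\label{thm:utc}
There is a function $\xi:[p_c,1)\to[2,\infty)$ with the following property. For each $p_0\in[p_c,1)$, there exist $\bar p\in(p_0,1)$ and $c,C>0$ such that
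\begin{equation}\label{eq:utc}
cN^{(2-\xi(p))n}\le I_n(p)\le CN^{(2-\xi(p))n}\quad\text{for all }n\ge4,\ p\in[p_0,\bar p].
\end{equation}
Furthermore, $\xi(p)>2$ for Lebesgue-almost every $p$.
\end{theorem}

Our approach is taken from the work of Gao, Li and Qian \cite{GLQ} on multiple points of the Brownian loop soup, which builds on the separation lemmas of Kesten \cite{Kes} and Lawler \cite{Law}. They show that arms moving among obstacles of all sizes can be assumed well separated. They then use the FKG inequality to clear the obstacles around a junction, and glue two scales at constant cost. Because their constants are uniform in a parameter, the resulting estimate survives at the endpoint of the parameter range.

We carry out this program with removed squares as the obstacles and with $p$ as the parameter. Russo's formula gives $\xi(p)>2$ for almost every $p$, and uniformity turns this into $\xi(p_c)\ge2$. The separation lemma needs a different proof here, since our arms are not Markov processes (see Section~\ref{subsec:strategy}).

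In \cite{GLQ}, the value of the exponent comes from SLE. We get $\xi(p_c)\le2$ from criticality instead: a differential inequality shows that if $\xi(p)>2$, then crossings survive a small decrease of $p$. This step is inspired by Kesten's stability of arm events \cite{Kes} and by the susceptibility bounds of \cite{AN}. The upper bound in Theorem~\ref{thm:length} uses a comparison of derivatives in the manner of Aizenman and Grimmett \cite{AG}.

\subsection{Structure of the paper}
Section~\ref{sec:pre} sets up the notation, the crossing estimates and the four-arm events. Section~\ref{sec:utc} derives the up-to-constants estimates from the separation lemma, which is then proved in Section~\ref{sec:sep}. Section~\ref{sec:diff} contains the differential inequality, and Section~\ref{sec:finite} a finite-size criterion for percolation. The three theorems are assembled in Section~\ref{sec:proofs}.

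\section{Preliminaries}\label{sec:pre}
This section gathers the definitions and the basic estimates.

\subsection{Notation}
Distances, diameters and balls refer to the supremum norm. Constants $c,C$ are positive, may vary between lines, and may always depend on $N$.

For $n\ge0$, an \emph{$n$-square}, or square of level $n$, is a set $N^{-n}(z+[0,1]^2)$ with $z\in\Zb^2$. A \emph{vertex} is a corner of a square of any level. For an $n$-square $Q$ and $j\le n$, let $Q_j$ be the $j$-square containing $Q$. Let $\Lambda(Q)$ be the block of nine $n$-squares centered at $Q$. If $j<n$, then
\begin{equation}\label{eq:gap}
\Lambda(Q)\subset\Lambda(Q_j)\quad\text{and}\quad\operatorname{dist}(\Lambda(Q),\partial\Lambda(Q_j))\ge N^{-j}/2 .
\end{equation}
Write $U=[0,1]^2$ and $\Lambda=\Lambda(U)$, and let $\ell_1,\ell_2$ be the vertical sides of $U$. An \emph{$n$-polygon} is a finite union of $n$-squares. It is \emph{linked} if its squares are connected through common edges. An \emph{$n$-domino} is a linked union of two $n$-squares. For polygons $W,W'$, let $W\ominus W'$ be the closure of $W\setminus W'$.

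Every square of the plane of level $n\ge1$ is \emph{open} or \emph{closed}, independently of the others. The probability of being open is called the \emph{parameter} of level $n$. Under $\Pb_p$ all parameters equal $p$. Level $0$ is deterministic: the squares of a given $0$-polygon $\Pi$, the \emph{pattern}, are open, and the others are closed. A square is \emph{retained} if it and all its ancestors are open.

For a polygon $W$, let $A_n[W]$ be the union of the retained $n$-squares contained in $W$, and let $A[W]$ be the intersection of these sets over all large $n$. Put $A=A[\Pi]$, so that $A=F$ when $\Pi=U$. We write $A^k_n[W]$, $A^k[W]$ and $A^k$ for the sets obtained when all squares of the plane of level at most $k$ are declared open.

A continuous path is \emph{proper} if it avoids all vertices. An \emph{open path in $W$} is a proper path in $A[W]$. Two sets are \emph{joined in $W$} if an open path in $W$ meets both. The sets $A[W]$ are compact and $A[W\cup W']=A[W]\cup A[W']$. Hence a non-constant open path in $W$ which visits $W'$ only at its first or last instant is an open path in $W\ominus W'$. We use this whenever we stop a path. The existence of a path with given properties will always be an analytic event, and we work with completed measures.

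We use the FKG and BK inequalities and Russo's formula \cite{Gri}. By \emph{finite energy} we mean that changing the states of boundedly many squares changes probabilities by a bounded factor. For the facts of plane topology that we quote, see \cite{Why}.

\subsection{Crossings}
The only results on fractal percolation that we import are the following.

\begin{theorem}[\cite{CCD,Mee}]\label{thm:input}
There is $p_c\in(0,1)$ such that $\theta(p)>0$ if and only if $p\ge p_c$. For $p\ge p_c$, with positive probability $F$ contains a non-constant continuous path.
\end{theorem}

Estimates like the next one go back to \cite{CCD}. We include a proof of the form that we need.

\begin{lemma}\label{lem:rsw}
Let $p\in[p_c,1)$. Almost surely, no $A^k$ contains a vertex, and for every rectangular polygon $W$, the set $A^k[W]$ contains paths crossing $W$ in both directions for all large $k$.
\end{lemma}
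\begin{proof}
A vertex lies in at most four $n$-squares, each of which survives in $A^k$ with probability $p^{n-k}$. This gives the first claim.

Let $\mathcal S$ be the set of paths $\gamma:[0,1]\to\mathbb C$ such that, for every $\eps>0$, almost surely some $A^k$ contains a path uniformly within $\eps$ of $\gamma$. As $A^k$ increases with $k$, this is a tail event, so positive probability suffices. By separability of the path space, almost surely every path in $F$ belongs to $\mathcal S$. Since $F$ has zero area, Theorem~\ref{thm:input} gives $\gamma\in\mathcal S$ with $a:=\gamma(1)-\gamma(0)\ne0$ and with range of zero area. The set $\mathcal S$ is closed, and stable under multiplication by $1/N$ and by $\mathrm i$. It is stable under $N$-adic translations, hence under all translations.

Extend $\gamma$ by $\gamma(s+1)=\gamma(s)+a$, and put $g(s,t)=\gamma(s)-\mathrm i\gamma(t)$. Take a point $v$ outside the image under $g$ of the integer grid lines. Since $g$ is within bounded distance of $a(s-\mathrm it)$, the image of the boundary of a large square winds around $v$. The same is then true for one of its unit cells. By periodicity, $g(\partial[0,1]^2)$ winds around some point $v_0$, and so also around $v_0-u$ for some small $u>0$. Winding numbers are stable under small perturbations. Therefore any path close enough to $\mathrm i\gamma+v_0$ meets any path close enough to $\gamma$ or to $\gamma+u$.

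It follows that good approximations of the paths $\gamma+ju$ and $\mathrm i\gamma+v_0+ju$, for $0\le j\le J$, have a connected union. Its height is bounded, while its length tends to infinity with $J$. Scaling, rotating and translating this chain gives the required crossings.
\end{proof}

Call a $j$-domino $W$ \emph{crossed} if $A^j[W]$ contains a proper path joining its short sides. By Lemma~\ref{lem:rsw} and monotonicity, the $\Pb_p$-probability of this event is bounded below, uniformly in $j$ and $p\ge p_c$.

For a linked $j$-polygon $P$, the \emph{mesh event} $M(P)$ is the event that all squares in $P$ of levels $j+1,\dots,j+4$ are open and all $(j+4)$-dominoes in $P$ are crossed. It is increasing. If all parameters are at least $p_c/2$ and each $(j+4)$-domino is crossed with probability at least $\delta$, then FKG gives
\begin{equation}\label{eq:mesh}
\Pb(M(P))\ge c,
\end{equation}
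where $c$ depends on $\delta$ and on the number of $j$-squares in $P$.

\begin{lemma}\label{lem:mesh}
Suppose that $M(P)$ holds and the $j$-squares of $P$ are retained. Then every row or column of $(j+4)$-squares in $P$ is crossed lengthwise by an open path. Moreover, any two open paths in $P$ of diameter at least $N^{-j}/2$ are joined in $P$.
\end{lemma}
\begin{proof}
We may take $j=0$. Choose a crossing of each domino, and let $\Gamma$ be their union. The crossings of two perpendicular dominoes with a common square meet in that square. Hence $\Gamma$ is path-connected and contains a lengthwise crossing of every row and column.

A path in $P$ of diameter at least $1/2$ has a point $x$ at distance at least $1/5$ from $\Zb^2$. The closed ball of radius $1/8$ around $x$ meets at most two unit squares, and these are adjacent. So the path has a piece of diameter at least $1/8$ inside a rectangular $0$-polygon contained in $P$. This piece traverses a row or a column of that rectangle, and therefore meets $\Gamma$.
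\end{proof}

\subsection{Pinched squares and bottlenecks}
For a retained $n$-square $Q$, let $P(Q)$ be the largest linked union of retained $n$-squares of $\Lambda(Q)$ that contains $Q$. Note that $P(Q)\subset P(Q_j)$ for $j\le n$. The other retained $n$-squares of $\Lambda(Q)$ meet $P(Q)$ only at vertices. Consequently,
\begin{equation}\label{eq:local}
\text{an open path in $\Lambda(Q)$ that meets $P(Q)$ is an open path in $P(Q)$.}
\end{equation}
Our four-arm event is the following.

\begin{definition}
Let $j<n$. A retained $n$-square $Q$ is \emph{$j$-pinched} if there are two open paths in $\Lambda(Q_j)\ominus P(Q)$ from $P(Q)$ to $\partial\Lambda(Q_j)$, called \emph{arms}, which are not joined in $\Lambda(Q_j)\ominus P(Q)$. By convention, every retained $n$-square is $n$-pinched. Let $X_n$ be the number of $0$-pinched $n$-squares in $U$, and let $Z_n=Z_n(p)$ be the maximum of $\Eb_pX_n$ over all patterns. It is enough to consider patterns $\Pi\subset\Lambda$.
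\end{definition}

\begin{lemma}\label{lem:factor}
If an $n$-square $Q$ is $0$-pinched and $j\le n$, then $Q_j$ is $0$-pinched and $Q$ is $j$-pinched. Given the levels up to $j$, the first of these two events depends only on squares outside $P(Q_j)$, and the second only on squares inside $P(Q_j)$.
\end{lemma}
\begin{proof}
We may assume $0<j<n$. For the first event, keep the parts of the arms after their last visits to $P(Q_j)$. For the second, stop the arms on $\partial\Lambda(Q_j)$. The last claim follows from the definition and \eqref{eq:local}.
\end{proof}

By scaling, Lemma~\ref{lem:factor} gives $Z_{j+n}\le Z_jZ_n$. Hence the limit
\begin{equation}\label{eq:fekete}
\lambda=\lambda(p):=\lim_{n\to\infty}Z_n^{1/n}\in[0,N^2]\quad\text{exists, and}\quad Z_n\ge\lambda^n\text{ for all }n\ge1.
\end{equation}

We use two global events. The event $H$ refers to the pattern $U$, and says that an open path joins $\ell_1$ to $\ell_2$. Corollary~\ref{cor:regular} will show that, for $p\in[p_c,1)$, it agrees a.s.\ with the event defining $\theta(p)$. The event $E$ refers to the pattern $[-1,3]^2\setminus(0,2)^2$, and says that an open loop winds around $(1,1)$. Such a loop crosses the domino $[0,2]\times[2,3]$. Therefore, using compactness for the second claim,
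\begin{equation}\label{eq:Eh}
h_n(q)\ge\Pb(E)\ \text{ if levels $1,\dots,n$ have parameter $q$},\qquad\text{and}\qquad\theta(q)\ge\inf_nh_n(q).
\end{equation}
By \eqref{eq:mesh} and Lemma~\ref{lem:mesh}, we have $\Pb_{p_c}(E)>0$.

Let $G\in\{H,E\}$. A square $R$ inside the pattern is \emph{admissible} if its level is at least $4$ and, in the case $G=H$, if $R_4$ meets $\Sigma$. In that case $\Lambda(R)$ is disjoint from $\ell_1\cup\ell_2$.

\begin{lemma}\label{lem:reroute}
Let $R$ be admissible and let $B$ be a polygon in the interior of $\Lambda(R)$. Suppose that $G$ is realized by a proper path in $A\cup B$, and that any two open paths in $\Lambda(R)$ from $B$ to $\partial\Lambda(R)$ are joined in $\Lambda(R)$. Then $G$ occurs.
\end{lemma}
\begin{proof}
The path can be parametrized to start and end outside $\Lambda(R)$. Finitely many of its excursions into the interior of $\Lambda(R)$ meet $B$. Each of these begins and ends with an open path between $\partial\Lambda(R)$ and $B$, so it can be replaced by an open path in $\Lambda(R)$ with the same endpoints. When $G=E$, the winding number is unchanged, because $\Lambda(R)$ is convex and does not contain $(1,1)$.
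\end{proof}

\begin{definition}
A retained square $Q$ is a \emph{bottleneck} for $G$ if $G$ is realized by a proper path in $A\cup P(Q)$, but not by an open path in $\Pi\ominus P(Q)$.
\end{definition}

An open square which is pivotal for $G$ is a bottleneck. Given the levels up to that of $Q$, whether $Q$ is a bottleneck does not depend on the squares inside $P(Q)$.

\begin{lemma}\label{lem:bottle}
Let $Q$ be an $n$-square.
\begin{enumerate}[(i)]
\item If $Q$ is a bottleneck and $Q_j$ is admissible, then $Q_j$ is a bottleneck and $Q$ is $j$-pinched.
\item Suppose that $Q_{n-1}$ is admissible, that all parameters are at least $p_c/2$, that level $n-1$ has parameter at most $\bar p<1$, and that each $(n+3)$-domino is crossed with probability at least $\delta$. Then
\[
\Pb(Q\text{ is a bottleneck})\le C(\delta,\bar p)\sum_{S}\Pb(S\text{ is pivotal for }G),
\]
where the sum is over the nine $(n-1)$-squares of $\Lambda(Q_{n-1})$.
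\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first claim holds because $P(Q)\subset P(Q_j)$. For the second, assume $j<n$, close the $n$-squares of $P(Q)$, and apply Lemma~\ref{lem:reroute} with $B=P(Q)$.

(ii) Put $R=Q_{n-1}$, and condition on everything except the squares of level at least $n$ in $P(R)$. This determines whether $R$ is a bottleneck. Let $B$ be the union of the $n$-squares in $\Lambda(Q)\cap P(R)$, and let $G^+$ be the increasing event that $G$ is realized by a proper path in $A\cup B$. If $Q$ is a bottleneck, then so is $R$, and $G^+$ holds. By \eqref{eq:gap}, \eqref{eq:local} and Lemmas~\ref{lem:mesh} and~\ref{lem:reroute}, we have $G^+\cap M(P(R))\subset G$. So FKG and \eqref{eq:mesh} give
\[
\Pb(Q\text{ is a bottleneck})\le C\,\Pb(\{R\text{ is a bottleneck}\}\cap G).
\]
On the last event, close the $(n-1)$-squares of $P(R)$ one at a time. One of them is pivotal when its turn comes. We conclude by finite energy.
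\end{proof}

\section{Up-to-constants estimates}\label{sec:utc}
Here we estimate the numbers of pinched squares and bottlenecks, taking the separation lemma for granted until Section~\ref{sec:sep}. We work under $\Pb_p$ with $p\in[p_c,1)$.

\subsection{Statement of the results}
Fix a $4$-square $R$ which is admissible for $H$. Let $J_n$ be the expected number of $(n+4)$-squares in $R$ which are bottlenecks for $H$. By Lemma~\ref{lem:bottle}(i), $J_n\le Z_n$.

\begin{proposition}\label{prop:utc}
For each $p_0\in[p_c,1)$, there exist $\bar p\in(p_0,1)$ and $c,C>0$ such that, for all $p\in[p_0,\bar p]$ and $n\ge0$, we have $\lambda\ge c$ and
\[
c\lambda^n\le J_n\le Z_n\le C\lambda^n .
\]
\end{proposition}

We now describe the configurations that can be glued. A \emph{$k$-port} is a linked $k$-polygon $T$ whose $k$-squares are retained. A set $Y$ \emph{feeds} $T$ in $D$ if some open path in $D$ starts in $Y$ and ends with an open path in $T$ of diameter at least $N^{-k}$. Fix an integer $m\ge4$.

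\begin{definition}[Separated at the inner end]\label{def:in}
Let $Q\subset R$ be a retained $l$-square with $l\ge5$, and let $D=U\ominus P(Q)$. We call $Q$ a \emph{separated bottleneck} if there are disjoint $(l+m)$-ports $T_1,T_2\subset D\cap\Lambda(Q_{l-1})$ such that
\begin{itemize}
\item for $i=1,2$, the port $T_i$ shares a segment with $\partial P(Q)$, and $\ell_i$ feeds $T_i$ in $D$;
\item $\ell_1\cup T_1$ and $\ell_2\cup T_2$ are not joined in $D$.
\end{itemize}
Let $J_n^*$ be the expected number of separated bottlenecks of level $n+4$.
\end{definition}

\begin{definition}[Separated at the outer end]\label{def:out}
Let $Q\subset U$ be a retained $n$-square with $n\ge2$, and let $D=\Lambda\ominus P(Q)$. We call $Q$ a \emph{separated pinch} if there are disjoint $m$-ports $T'_1,T'_2\subset\Lambda\ominus\Lambda(Q_1)$ such that
\begin{itemize}
\item for $i=1,2$, the port $T'_i$ shares a segment with $\partial\Lambda$, and $P(Q)$ feeds $T'_i$ in $D$;
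\item $T'_1$ and $T'_2$ are not joined in $D$.
\end{itemize}
Let $Z_n^*$ be the maximum over patterns of the expected number of separated pinches of level $n$.
\end{definition}

In both definitions, the second condition does not depend on the strict descendants of the port squares. Indeed, a path violating it has a subpath which still violates it and which visits the ports at most at its endpoints. For given ports, both events are therefore \emph{increasing} in these descendants.

\begin{lemma}[Separation lemma]\label{lem:sep}
For all $p_0\in[p_c,1)$ and $\eps>0$, there exist $m\ge4$ and $\bar p\in(p_0,1)$ such that, for all $p\in[p_0,\bar p]$,
\[
J_n^*\ge J_n-\eps J_{n-1}\quad(n\ge1),\qquad Z_n^*\ge Z_n-\eps Z_{n-1}\quad(n\ge2).
\]
\end{lemma}

\subsection{Gluing separated configurations}
\begin{lemma}\label{lem:glue}
For $p_c\le p\le\bar p<1$, $n\ge1$ and $n'\ge2$, we have $J_{n+n'+3}\ge c(m,\bar p)\,J_n^*Z_{n'}^*$.
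\end{lemma}
\begin{proof}
Put $l=n+4$. Fix an $l$-square $Q\subset R$, an $n'$-square $Q'\subset U$, and a pattern $\Pi\subset\Lambda$ attaining $Z^*_{n'}$. There are at most $C(m)$ possible values of $(P(Q),T_1,T_2)$ in Definition~\ref{def:in}, and of $(T_1',T_2')$ in Definition~\ref{def:out}. Fix the most likely values $(P,T_1,T_2)$ and $(T'_1,T'_2)$, and let $\mathcal A$ and $\mathcal A'$ be the corresponding events.

Choose an $(l+3)$-square $Q^\circ$, depending only on $Q$, such that $\Lambda^\circ=\Lambda(Q^\circ)$ lies in the interior of $Q$. Transport $Q',\Pi,T_i'$ and $\mathcal A'$ by the homothety from $U$ onto $Q^\circ$, keeping their names. Distinct pairs $(Q,Q')$ give distinct transported squares. It thus suffices to prove that
\begin{equation}\label{eq:glue}
\Pb_p(Q'\text{ is a bottleneck})\ge c(m,\bar p)\,\Pb_p(\mathcal A)\,\Pb_p(\mathcal A').
\end{equation}

The open set $\operatorname{int}P\setminus\Lambda^\circ$ is connected, and it remains connected after removing a simple polygonal arc from $\partial P$ to $\partial\Lambda^\circ$. So it contains two disjoint arcs, the $i$-th running from the inside of an edge of $T_i$ to the inside of an edge of $T_i'$. Thickening them gives disjoint linked $(l+m')$-polygons $V_1,V_2\subset P\ominus\Lambda^\circ$, the \emph{corridors}, such that $V_i\cap\partial P$ is a segment in $T_i$ and $V_i\cap\Lambda^\circ$ is a segment in $T'_i$. Up to similarity there are finitely many cases, so we can take $m'\ge m+3$ depending only on $m$.

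Let $\mathcal B$ prescribe the states of the squares in $P$ of levels $l+1,\dots,l+3$, and of the squares in $P\ominus\Lambda^\circ$ of levels $l+4,\dots,l+m'$. We choose these states so that the retained $(l+3)$-squares of $\Lambda^\circ$ form $\Pi$, and the retained $(l+m')$-squares of $P\ominus\Lambda^\circ$ form $V_1\cup V_2$. The events $\mathcal A,\mathcal A',\mathcal B$ depend on disjoint sets of squares, and $\Pb_p(\mathcal B)\ge c(m,\bar p)$.

Let $\mathcal C$ be the event that all strict descendants of the port squares are open up to level $l+m'$, and that $M(T_i\cup V_i\cup T_i')$ holds for $i=1,2$, these sets being viewed as $(l+m')$-polygons. This is an increasing event of the strict descendants of the port and corridor squares, and $\Pb_p(\mathcal C)\ge c(m)$. Given all the other squares, $\mathcal A\cap\mathcal A'\cap\mathcal B$ is increasing too. By FKG,
\[
\Pb_p(\mathcal A\cap\mathcal A'\cap\mathcal B\cap\mathcal C)\ge c(m,\bar p)\,\Pb_p(\mathcal A)\,\Pb_p(\mathcal A').
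\]

We check that $Q'$ is a bottleneck on this event. By Lemma~\ref{lem:mesh}, both $\ell_1$ and $\ell_2$ are joined to $P(Q')$, so $H$ is realized by a proper path in $A\cup P(Q')$. Suppose that an open path in $U\ominus P(Q')$ joins $\ell_1$ to $\ell_2$. The compact sets $Y_i=\ell_i\cup T_i\cup V_i\cup T_i'$ are disjoint. Take a subpath from $Y_1$ to $Y_2$ which visits them only at its endpoints. It lies in the union of the disjoint compact sets $A[U\ominus P]$ and $A[\Lambda^\circ\ominus P(Q')]$, hence in one of them. In the first case it joins $\ell_1\cup T_1$ to $\ell_2\cup T_2$, contrary to $\mathcal A$. In the second it joins $T'_1$ to $T'_2$, contrary to $\mathcal A'$. This proves \eqref{eq:glue}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:utc}}
\begin{proof}[Proof of Proposition~\ref{prop:utc}, assuming Lemma~\ref{lem:sep}]
We begin with a crude bound, uniform in $p\in[p_0,(1+p_0)/2]$. With probability at least $c$, the retained $4$-squares are exactly those in the row of $R$, and this row is crossed. Then $R$ is open and pivotal. Next, if a square is open and pivotal and we close its children one at a time, then one of them is open and pivotal when its turn comes. By finite energy and induction, $J_n\ge c^{n+1}$. Since $J_n\le Z_n$, there is $c_0>0$ such that $\lambda\ge c_0$ and $J_1\ge c_0$.

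Apply Lemma~\ref{lem:sep} with $\eps=c_0/8$, taking $\bar p\le(1+p_0)/2$. For $0<t<1/\lambda$, the sum $\Phi=\sum_{n\ge1}J_nt^n$ is positive and finite. We have $\eps t\le1/8$ and $\eps t\le J_1t/8\le\Phi/8$. Since $J_0\le1$,
\[
\sum_{n\ge1}J_n^*t^n\ge\Phi-\eps t\Phi-\eps t\ge\Phi/2 .
\]
Lemma~\ref{lem:glue} now gives $\Phi\ge c\,t^{n'+3}Z_{n'}^*\,\Phi/2$ for every $n'\ge2$. Dividing by $\Phi$ and letting $t\nearrow1/\lambda$, we get $Z^*_{n'}\le C\lambda^{n'}$. By Lemma~\ref{lem:sep} again,
\[
\lambda^{-n}Z_n\le C+\tfrac18\lambda^{-(n-1)}Z_{n-1}\qquad(n\ge2).
\]
Hence $Z_n\le C_1\lambda^n$ for all $n$, with some $C_1\ge1$.

For the lower bound, apply Lemma~\ref{lem:sep} with $\eps=c_0/(2C_1)$, changing $m$ and decreasing $\bar p$. Then $J_1^*\ge c_0/2$, and $Z_n^*\ge\lambda^n/2$ for $n\ge2$ by \eqref{eq:fekete}. Lemma~\ref{lem:glue} yields $J_{n+4}\ge c\lambda^n$ for $n\ge2$. The crude bound covers the remaining indices.
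\end{proof}

\section{Separation lemma}\label{sec:sep}
This section is devoted to the proof of Lemma~\ref{lem:sep}.

\subsection{General proof strategy}\label{subsec:strategy}
In \cite{GLQ}, the arms are Brownian paths, which can be steered apart using the Markov property. Here the arms are made of the medium itself. The way to extend an arm is to open squares near its tip, and this might join it to the other arm.

We show that the connections between large components are already decided after $m$ steps, for some finite random $m$. Opening squares of higher level is then harmless. The same $m$ works for every set lying between the limit set and its $m$-th approximation. This makes the estimate uniform as $p\searrow p_0$, although we obtain no rate in $m$.

\subsection{Large components}
\begin{lemma}\label{lem:large}
Let $p\in[p_c,1)$, let $W$ be a polygon, and let $\rho>0$. Almost surely, the following holds for all large $m$. If $K$ is compact and $A^1[W]\subset K\subset A^1_m[W]$, then distinct components of $K$ of diameter at least $\rho$ lie in distinct components of $A^1_m[W]$.
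\end{lemma}
\begin{proof}
Take $\eta=N^{-l}\le\rho/100$, and fix a box containing a neighborhood of $W$. By Lemma~\ref{lem:rsw}, for some $k\ge l$ larger than the level of $W$, every $l$-square $S$ meeting the box is surrounded by a loop of $A^k$ inside $\Lambda(S)$. Then every path in the box of diameter at least $4\eta$ meets $A^k$.

Call a $k$-square \emph{vacant} if it is not one of the squares forming $A^1_k[W]$. Every point of $A^k\setminus A^1[W]$ lies in a vacant square. Consider the pairs $(x,y)$ of centers of vacant squares meeting the box which can be connected in $B(x,20\eta)\setminus A^1[W]$. For each such pair, fix one connecting path $\beta_{xy}$. These finitely many compact sets avoid $A^1[W]$, so they avoid $A^1_m[W]$ for all large $m\ge k$. Fix such an $m$.

Let $K_1,K_2$ be distinct components of $K$ of diameter at least $\rho$. There is a Jordan curve $\beta$ in the box which avoids $K$ and separates $K_1$ from $K_2$. Its diameter is at least $\rho$. Cut it into arcs with diameters between $4\eta$ and $8\eta$. Each arc contains a point of $A^k$, which lies in a vacant square. From that point, add a straight detour to the center of the square and back. The detours avoid $K$, because $K$ misses the interiors of vacant squares.

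We now have a loop made of pieces which avoid $K$, have diameter at most $18\eta$, and run between centers of vacant squares. Replace each piece by the corresponding $\beta_{xy}$. A piece and its replacement form a loop in $B(x,20\eta)\setminus K$. This small loop does not wind around $K_i$, since $K_i$ is connected and leaves the ball. So the new loop still has different winding numbers around $K_1$ and $K_2$. It avoids $A_m^1[W]$, which proves the lemma.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $p\in[p_c,1)$. Almost surely, for every polygon $W$, any two points in the same component of $A[W]$ are joined in $W$.
\end{corollary}
\begin{proof}
Each $A[W]$ equals $A^1[W']$ for some polygon $W'$. By Lemma~\ref{lem:large}, it therefore has finitely many components of diameter at least $\rho$, for every $\rho>0$.

Let $K$ be a component of $A[W]$ with more than one point, and let $x\in K$. For large $n$, let $W_n$ be the union of the $n$-squares of $W$ containing $x$. For small $r$, we have $K\cap\overline B(x,r)\subset A[W_n]$. By the boundary bumping theorem, every point of $K\cap B(x,r/2)$ lies in a component of $A[W_n]$ of diameter at least $r/2$. There are finitely many of these, so all points of $K$ close enough to $x$ lie in the one containing $x$. Thus every point of $K$ has arbitrarily small connected neighborhoods in $K$. Hence $K$ is a locally connected continuum, and so it is path-connected. Its paths are proper by Lemma~\ref{lem:rsw}.
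\end{proof}

\subsection{Proof of the separation lemma}
\begin{proof}[Proof of Lemma~\ref{lem:sep}]
For a $1$-polygon $W\subset\Lambda$, let $\mathcal G(W)$ be the following event: any two paths in $A^1[W]$ of diameter at least $1/4$ which lie in the same component of $A^1_m[W]$ are connected by a proper path in $A^1[W]$. This event depends only on the squares of level at least $2$ in $W$.

Couple all values of $p$ monotonically. If $p\ge p_0$ and the two configurations agree in $W$ up to level $m$, then the set $A^1[W]$ at parameter $p$ is a valid choice of $K$ in Lemma~\ref{lem:large} at parameter $p_0$. Choose first $m\ge4$ large and then $\bar p$ close to $p_0$. Together with Corollary~\ref{cor:regular}, this gives
\begin{equation}\label{eq:good}
\Pb_p(\mathcal G(W)^c)\le\eps N^{-2}\quad\text{for all such $W$ and all }p\in[p_0,\bar p].
\end{equation}

Ports are built as follows. Let $\gamma$ be an open path in a polygon $D$, ending at $z$, and let $\gamma'$ be its part after it is last at distance $N^{-k}$ from $z$. In our applications, $D$ coincides with a $k$-polygon near $\gamma'$. Let $T$ be the union of the $k$-squares $S\subset D$ for which $A[S]$ meets $\gamma'$. Since $\gamma'$ is proper, $T$ is linked. So $T$ is a $k$-port within distance $2N^{-k}$ of $z$, and it is fed by the starting point of $\gamma$. If $z\in\partial D$, then $T$ shares with $\partial D$ a segment containing $z$.

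\smallskip\noindent\textbf{Pinched squares.}
Take a pattern attaining $Z_n$, and let $Q\subset U$ be a $0$-pinched $n$-square. Let $W$ be the union of the retained $1$-squares in $\Lambda\ominus P(Q_1)$. Given level $1$, the event $\mathcal G(W)$ is independent of the event that $Q$ is $1$-pinched. By \eqref{eq:good}, the expected number of $0$-pinched $Q$ for which $\mathcal G(W)$ fails is at most $\eps Z_{n-1}$. It remains to show that $Q$ is a separated pinch when $\mathcal G(W)$ holds.

Let $\gamma_1,\gamma_2$ be the arms, and put $D=\Lambda\ominus P(Q)$. Let $T_1',T_2'$ be the $m$-ports at their ends on $\partial\Lambda$. By \eqref{eq:gap}, these ports are at distance at least $1/4$ from $\Lambda(Q_1)$. The parts of the arms after their last visits to $P(Q_1)$ are open paths in $W$ of diameter at least $1/2$, and they are not joined in $W$. By $\mathcal G(W)$, they lie in different components $\mathcal K_1,\mathcal K_2$ of $A_m[W]$. Since $T_i'\subset\mathcal K_i$, the ports are disjoint.

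Suppose that an open path in $D$ runs from $T_1'$ to $T_2'$. It must visit $P(Q_1)$, because $\mathcal K_1\ne\mathcal K_2$. Its part before the first visit lies in $\mathcal K_1$ and has diameter at least $1/4$, so it is joined to $\gamma_1$ in $W$. Likewise, its part after the last visit is joined to $\gamma_2$. Then the arms are joined in $D$, a contradiction.

\smallskip\noindent\textbf{Bottlenecks.}
Let $Q\subset R$ be a bottleneck of level $l=n+4$, with parent $Q^-$. Let $W$ be the union of the retained $l$-squares in $P(Q^-)\ominus P(Q)$. Define $\mathcal G(W)$ by rescaling $Q^-$ to $U$. Given the levels up to $l$, this event is independent of the event that $Q^-$ is a bottleneck. So the expected number of bottlenecks $Q$ for which $\mathcal G(W)$ fails is at most $\eps J_{n-1}$.

Assume $\mathcal G(W)$, and put $D=U\ominus P(Q)$. There are open paths $\gamma_i$ in $D$ from $\ell_i$ to $P(Q)$, and they are not joined in $D$. Let $T_1,T_2$ be the $(l+m)$-ports at their ends. By \eqref{eq:local}, the parts of $\gamma_1,\gamma_2$ after their last visits to $\partial\Lambda(Q^-)$ are open paths in $W$. As before, they lie in different components of $A_{l-1+m}[W]$, and these components contain $T_1$ and $T_2$ respectively.

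An open path in $D$ from $T_i$ to $T_{3-i}\cup\ell_{3-i}$ must therefore reach $\partial\Lambda(Q^-)$. Its part up to that time is an open path in $W$ of rescaled diameter at least $1/4$, so it is joined to $\gamma_i$. Hence, if $\ell_1\cup T_1$ and $\ell_2\cup T_2$ were joined in $D$, then so would be $\ell_1$ and $\ell_2$. This is impossible for a bottleneck, so $Q$ is separated.
\end{proof}

\section{A differential inequality}\label{sec:diff}
The aim of this section is to show that $p$ can be lowered when there are few pinched squares. Put $\delta_0=\Pb_{p_c}(E)/2>0$.

\begin{proposition}\label{prop:stable}
There is $c_1\in(0,p_c/2]$ such that, for all $p\in[p_c,1)$ and $n\ge1$,
\[
h_n(q)\ge\delta_0\quad\text{whenever}\quad q\ge p-c_1\Big(\sum_{j=0}^nZ_j(p)\Big)^{-2}.
\]
\end{proposition}

Fix $p$. For $q\in[p_c/2,p]$, let $\Pb_{n,q}$ have parameter $q$ at levels $1,\dots,n$ and parameter $p$ at all higher levels. Define
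\[
\chi_n(q):=\max_{0\le k\le n}\ \max_{\Pi\subset\Lambda}\ \Eb_{k,q}\sum_{j=0}^kX_j\ \ge1 .
\]
This is a maximum of finitely many polynomials in $q$.

\begin{lemma}\label{lem:diff}
There is $C$, depending only on $N$, such that for every pattern $\Pi\subset\Lambda$,
\begin{equation}\label{eq:diff}
-\frac{d}{dq}\,\Eb_{n,q}\sum_{j=0}^nX_j\le C\chi_n(q)^3 .
\end{equation}
\end{lemma}
\begin{proof}
Let $Q\subset U$ be a $j$-square and $S\subset\Lambda$ an $l$-square, with $1\le j,l\le n$. Call $(Q,S)$ a \emph{creating pair} if $Q$ is not $0$-pinched but becomes so when $S$ is closed. Differentiating the product measure shows that the left side of \eqref{eq:diff} is at most $q^{-1}$ times the expected number of creating pairs.

In a creating pair, both squares are retained, and $S_0\subset P(Q_0)$ by \eqref{eq:local}. Here and below, $P(\cdot)$ refers to the original configuration, in which $S$ is open. Let $i$ be the largest integer less than $\min(j,l)$ such that $S_i\subset P(Q_i)$. Put $a=\max(i-1,0)$ and $b=i+4$. We record four facts.
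\begin{enumerate}[(a)]
\item \emph{We have $P(Q_i)\cup P(S_i)\subset P(Q_a)$, and $Q_a$ is $0$-pinched.} The union is linked and retained. It lies in $\Pi\subset\Lambda$, and within $2N^{-i}$ of $Q_i$, so it is contained in $\Lambda(Q_a)$ and hence in $P(Q_a)$. By Lemma~\ref{lem:factor}, $Q_a$ is $0$-pinched after $S$ is closed, and this event does not depend on the state of $S$.

\item \emph{If $j,l>b$, then $P(Q_b)$ and $P(S_b)$ have no square in common.} Otherwise their union is linked and lies within $3N^{-b}\le N^{-i-1}$ of $Q_b$. This gives $S_{i+1}\subset P(Q_{i+1})$, contrary to the choice of $i$.

\item \emph{If $j>b$, then $Q$ is $b$-pinched after $S$ is closed.} This is Lemma~\ref{lem:factor}.

\item \emph{If $l>b$, then $S$ is $b$-pinched after the $j$-squares of $P(Q)$ are closed.} Closing $S$ does not alter $P(Q)$, either because $l>j$ or by (b). Work in the configuration with $P(Q)$ closed, and let $P'(S)$ be the version of $P(S)$ there. The two arms which show that $Q$ becomes pinched are joined when $S$ is open, and not when $S$ is closed. Each has diameter at least $1/2$, so each has a point outside $\Lambda(S_b)$. An open path between these two points must meet $S$. Its parts before the first visit and after the last visit to $P'(S)$ contain two paths from $P'(S)$ to $\partial\Lambda(S_b)$. These are not joined in $\Lambda(S_b)\ominus P'(S)$, since otherwise the arms would remain joined when $S$ is closed.
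\end{enumerate}

Fix $i$ and $Q_a$. There are at most $C$ choices for the pair $(Q_{\min(j,b)},S_{\min(l,b)})$, so fix it too. Condition on the levels up to $b$ and on all squares outside $P(Q_a)$. This determines whether $Q_a$ is $0$-pinched, and it determines the sets in (b). After rescaling, the remaining squares have the parameters of $\Pb_{(n-b)^+,q}$.

When $j,l>b$, fact (b) shows that the modifications in (c) and (d) are irrelevant, and that the two events depend on disjoint sets of squares. The conditional expected number of such creating pairs, summed over $j$ and $l$, is therefore at most $\chi_n(q)^2$. When exactly one of $j,l$ exceeds $b$, the modification in (c) or (d) only affects the levels up to $b$, so it amounts to a change of pattern. The bound is then $\chi_n(q)$. When $j,l\le b$, there is only one pair.

Finally, each value of $a$ comes from at most two values of $i$. The expected number of $0$-pinched squares $Q_a$, summed over $a$, is at most $\chi_n(q)$. This proves \eqref{eq:diff}.
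\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
By monotonicity we may assume $q\le p$. Put $\chi=\sum_{j\le n}Z_j(p)$, so that $\chi\ge\chi_n(p)\ge1$. Integrating \eqref{eq:diff} for each $k\le n$ and each pattern gives
\[
\chi_n(q)\le\chi+C\int_q^p\chi_n(s)^3\,ds .
\]
If $c_1$ is small, continuity then shows that $\chi_n(q)\le2\chi$ for all $q\in[p-c_1\chi^{-2},p]$.

By Lemma~\ref{lem:bottle}(i), an open square of level at least $4$ which is pivotal for $E$ is $4$-pinched. Russo's formula thus gives $\frac d{dq}\Pb_{n,q}(E)\le C\chi_n(q)$. On the same interval, and for $c_1$ small enough,
\[
\Pb_{n,q}(E)\ge\Pb_p(E)-2Cc_1\chi^{-1}\ge\delta_0 .
\]
The proposition follows from \eqref{eq:Eh}.
\end{proof}

\section{A finite-size criterion}\label{sec:finite}
We now show that crossings which survive many steps force the parameter to be nearly critical.

\begin{proposition}\label{prop:finite}
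For every $\delta>0$, there is $C(\delta)$ such that if $q\in[p_c/2,p_c)$, $n\ge1$ and $h_n(q)\ge\delta$, then $p_c-q\le C(\delta)/n$.
\end{proposition}

We first find a step of the construction which rarely splits a large cluster. We then show that this step can be repeated forever, at the price of a small increase of the parameter.

Fix $q,n,\delta$ as in the proposition. Start with all squares of positive level open. During the time interval $[j-1,j]$, lower the parameter of level $j$ linearly from $1$ to $q$. In the monotone coupling, the squares of $\Lambda$ close one at a time. Let $\nu_t$ be the law at time $t$.

Call a retained square $S\subset U$ a \emph{splitter} if there are two open paths in $\Lambda\ominus S$ from $S$ to $\partial\Lambda$ which are not joined in $\Lambda\ominus S$. Let $z(t)$ be the $\nu_t$-expected number of splitters of level $\lceil t\rceil$, summed over all patterns $\Pi\subset\Lambda$.

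\begin{lemma}\label{lem:split}
We have $\int_0^nz(t)\,dt\le C(\delta)$.
\end{lemma}
\begin{proof}
Fix a pattern containing $U$. Let $K$ be the number of times $t\le n$ at which a splitter closes. An open square of level $\lceil t\rceil$ closes at rate at least $1-p_c$, so it is enough to bound $\Eb K$.

At any time $t\le n$, a \emph{cluster} is a maximal linked family of retained $n$-squares. Call it \emph{large} if it contains an open path from $U$ to $\partial\Lambda$. The large clusters seen at all times form a forest under inclusion. Each of the $K$ events produces a different node with at least two children. If $K\ge1$, the forest therefore has at least $K+1$ leaves. In each of $K+1$ leaves, choose a chain of squares crossing the annulus $\Lambda\ominus U$, and draw a simple crossing arc through their centers. These disjoint arcs cut the annulus into $K+1$ sectors.

Consider the two leaves bounding a sector, at the earlier of the times at which they appear. Both chains are then retained, and they belong to different clusters. By planar duality, the sector is crossed at that time by a chain of closed squares of the annulus, possibly touching at corners. These squares avoid the two arcs, so they lie in the sector. They are still closed at time $n$.

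Thus, at time $n$, the annulus is crossed by $K+1$ chains that use disjoint sets of closed squares. At most eight of these chains use a square of level $0$. A crossing chain of closed squares of positive level is incompatible with $M(\Lambda\ominus U)$, by Lemma~\ref{lem:mesh}. Since $h_n(q)\ge\delta$, this mesh event has $\nu_n$-probability at least $c(\delta)$, by \eqref{eq:mesh}. The BK inequality now gives $\Pb(K\ge k+7)\le(1-c(\delta))^k$ for all $k\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
By Lemma~\ref{lem:split}, there is $j\in\{1,\dots,n\}$ with $\int_{j-1}^jz\le C(\delta)/n$. Put $p=q+C_2\int_{j-1}^jz$, where $C_2=C_2(\delta)$ is chosen below. It suffices to show that $p\ge p_c$, so suppose that $p<p_c$.

For $m\ge5$, let $\mu_m$ have parameter $p$ at levels $1,\dots,m-2$, parameter $q$ at levels $m-1,\dots,m+j-1$, and parameter $1$ at all higher levels. We interpolate between $\mu_m$ and $\mu_{m+1}$. At time $s\in[0,1]$, give
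\[
\text{level $m-1$ the parameter }q+C_2\int_{j-1}^{j-1+s}z,\qquad\text{level $m+j$ the parameter }1-s(1-q).
\]
After rescaling, the levels above $m$ then follow $\nu_{j-1+s}$. Let $I(s)$ be the expected number of $(m-1)$-squares which are pivotal for $E$. Every $(m+3)$-domino is crossed with probability at least $h_n(q)\ge\delta$. By Lemma~\ref{lem:bottle}(ii) with $\bar p=p_c$, the expected number of $m$-squares which are bottlenecks for $E$ is at most $C_3(\delta)I(s)$.

Let $S$ be an open $(m+j)$-square which is pivotal for $E$. Then $S_m$ is a bottleneck. Closing $S$ and applying Lemma~\ref{lem:reroute} with $B=S$ shows that $S$ is a splitter once $S_m$ is rescaled to $U$. By \eqref{eq:local}, these two events are independent given the levels up to $m$. The expected number of such $S$ is therefore at most $C_3I(s)z(j-1+s)$. By Russo's formula,
\[
\frac{d}{ds}\Pb(E)\ge\big(C_2-q^{-1}C_3\big)\,I(s)\,z(j-1+s),
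\]
which is non-negative for $C_2=2C_3/p_c$. Hence $\mu_m(E)\ge\mu_5(E)>0$ for all $m\ge5$. By \eqref{eq:Eh}, this gives $\theta(p)>0$, contradicting $p<p_c$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:length} and~\ref{thm:utc}}\label{sec:proofs}
We first identify $\xi$ and prove that $\xi\ge2$. The two main theorems then follow from Propositions~\ref{prop:stable} and~\ref{prop:finite}.

\begin{proof}[Proof of Theorem~\ref{thm:utc}]
Define $\xi(p)$ by $\lambda(p)=N^{2-\xi(p)}$. By Corollary~\ref{cor:regular} and finite energy, the pivotal squares of the introduction are a.s.\ the squares pivotal for $H$. Open pivotal squares are bottlenecks, so summing over the admissible $4$-squares gives $I_n\le CZ_{n-4}$. Conversely, take $R$ containing the center of $U$, so that $\Lambda(R)\subset\Sigma$. Lemma~\ref{lem:bottle}(ii) gives $J_{n-3}\le CI_n$. Now \eqref{eq:utc} follows from Proposition~\ref{prop:utc}.

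The monotone function $\theta$ has a finite derivative almost everywhere. Raising the parameter at finitely many levels only, and using Russo's formula, we get
\begin{equation}\label{eq:russo}
\theta'(p)\ge\sum_{n\ge4}I_n(p)
\end{equation}
at every such point. So $\lambda(p)<1$, that is $\xi(p)>2$, for almost every $p\in[p_c,1)$.

Now fix any $p_0\in[p_c,1)$ and use the monotone coupling. Suppose that $Q$ is $0$-pinched at $p_0$. By Corollary~\ref{cor:regular}, its arms lie in different components of $A[\Lambda\ominus P(Q)]$. By compactness, they lie in different components of $A_k[\Lambda\ominus P(Q)]$ for some $k$ larger than the level of $Q$. For $p>p_0$ close enough to $p_0$, the levels up to $k$ are unchanged in $\Lambda$, so $Q$ is still $0$-pinched. Fatou's lemma gives
\[
Z_n(p_0)\le\liminf_{p\searrow p_0}Z_n(p).
\]
Let $p\searrow p_0$ through values with $\lambda(p)<1$. The constant in Proposition~\ref{prop:utc} is uniform, so
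\begin{equation}\label{eq:bounded}
\sup_nZ_n(p_0)<\infty .
\end{equation}
In particular $\lambda(p_0)\le1$, that is $\xi(p_0)\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $p\in[p_c,1)$, put $\chi(p)=\sum_{j\ge0}Z_j(p)$. If this sum is finite, Proposition~\ref{prop:stable} and \eqref{eq:Eh} show that $\theta(p-c_1\chi(p)^{-2})>0$, so that $p-c_1\chi(p)^{-2}\ge p_c$. Therefore
\[
\chi(p_c)=\infty\qquad\text{and}\qquad\chi(p)\ge\sqrt{c_1}\,(p-p_c)^{-1/2}\quad\text{for }p\in(p_c,1).
\]
The first statement gives $\lambda(p_c)\ge1$. Together with Theorem~\ref{thm:utc}, this proves $\xi(p_c)=2$ and \eqref{eq:main}.

By \eqref{eq:russo}, \eqref{eq:utc} and Proposition~\ref{prop:utc} at $p_0=p_c$, there is $\bar p>p_c$ such that for almost every $p\in(p_c,\bar p)$,
\[
\theta'(p)\ge c\sum_{n\ge0}\lambda(p)^n\ge c\,\chi(p)\ge c\,(p-p_c)^{-1/2}.
\]
The increment of a non-decreasing function is at least the integral of its derivative. Hence $\theta(p)-\theta(p_c)\ge c\sqrt{p-p_c}$ on $[p_c,\bar p]$. By monotonicity, this extends to $[p_c,1]$ with a smaller constant.
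\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
Let $\delta\le\delta_0$ and $p\in[p_c/2,p_c)$. By Proposition~\ref{prop:finite}, we have $h_n(p)<\delta$ whenever $n>C(\delta)/(p_c-p)$. This is the upper bound.

Write $L_\delta(p)=N^n$, so that $n\ge1$ and $h_n(p)<\delta_0$. By \eqref{eq:bounded}, we have $\sum_{j\le n}Z_j(p_c)\le Cn$. Proposition~\ref{prop:stable}, applied at $p_c$, then forces $p_c-p\ge cn^{-2}$. This is the lower bound.
\end{proof}

\end{document}
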